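# Two-variable logic on data trees is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ on finite unranked ordered data trees is decidable, a problem open since 2006. It is known to be equivalent to reachability in extended branching vector addition systems with states (EBVASS). We decide reachability for a larger class: branching counter systems whose rules are arbitrary monotone Presburger relations. The algorithm runs in hyper-Ackermannian time. This is the first complexity upper bound even for ordinary branching VASS, and for provability in multiplicative exponential linear logic.

## 1. Introduction

A *data tree* is a finite unranked ordered tree in which each node carries a label from a finite alphabet and a value from an infinite domain. The logic $\mathrm{FO}^2(<,+1,\sim)$ is two-variable first-order logic with label tests, the child and next-sibling relations ($+1$), the descendant and following-sibling relations ($<$), and equality of data values ($\sim$).

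### Previous results

On data words this logic is decidable [3]. Kara, Schwentick and Tan [13] characterised the existential monadic extension of its order-free fragment by weak data automata.

On data trees, Bojańczyk, David, Muscholl, Schwentick and Segoufin [4] proved the order-free fragment decidable. They left the full logic open and showed that it is at least as hard as reachability in branching VASS (BVASS). Jacquemard, Segoufin and Dimino [12] proved that its satisfiability problem is inter-reducible with reachability in EBVASS.

In July 2026, Bizière, Leroux and Sutre [2] proved BVASS reachability decidable. Their algorithm enumerates semilinear invariants and gives no complexity bound. They list both the complexity of BVASS reachability and the decidability of EBVASS reachability as open. The best lower bound is the Ackermann-hardness inherited from VASS [6, 16].

### New results

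A *system* of dimension $d$ has a finite set $Q$ of states and finitely many *rules*. A rule has a shape $q_1,\dots,q_m\to q$ with $m\in\{0,1,2\}$, and a set $T\subseteq(\mathbb N^d)^{m+1}$ of *instances* $(x_1,\dots,x_m,y)$. The $x_j$ are the *premises* and $y$ is the *conclusion*. Rules must be *monotone*:

> Adding the same vector $v\in\mathbb N^d$ to one premise and to the conclusion of an instance gives an instance.

Instances with $m=0$ are *axioms*, and monotonicity does not restrict them. A *derivation* is a finite tree labelled by configurations in $Q\times\mathbb N^d$ in which each node follows from its children by a rule. Let $R_q$ be the set of $y$ such that $(q,y)$ is the root of a derivation.

**Theorem A.** *Given a system with Presburger-definable rules, a state $q$ and a Presburger-definable set $S$, one can decide whether $R_q\cap S\neq\emptyset$. On inputs of size $n$ and dimension $d$ this takes time $F_{\omega^{c(d+1)}}(n)$, for an absolute constant $c$. In particular, the problem is in $\mathbf F_{\omega^\omega}$.*

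Here $F_\alpha$ is the fast-growing hierarchy and $\mathbf F_{\omega^\omega}$ is the hyper-Ackermannian class of [19].

**Corollary B.**

1. *Reachability in EBVASS is decidable and belongs to $\mathbf F_{\omega^\omega}$.*
2. *Satisfiability of $\mathrm{FO}^2(<,+1,\sim)$ and of $\mathrm{EMSO}^2(<,+1,\sim)$ on data trees is decidable.*
3. *BVASS reachability and provability in multiplicative exponential linear logic (MELL) belong to $\mathbf F_{\omega^\omega}$.*
4. *Observational equivalence is decidable for the finitary fragment of ML studied in [5].*

*Proof.* A BVASS has constant axioms, unary rules $y=x+a$ and binary rules $y=x+z$. An EBVASS also has finitely many triples of counters $(i_j,i'_j,i''_j)$. At a binary node it chooses numbers $n_j\ge0$. For each $j$ it removes $n_j$ from counter $i_j$ of one child and from counter $i'_j$ of the other. It then adds the two vectors, and adds each $n_j$ to counter $i''_j$.

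This relation is Presburger-definable. It is monotone because the same $n_j$ remain available when a premise grows. This proves (1) and the first half of (3).

Item (2) follows by the reduction to EBVASS reachability in [12], treating existentially quantified sets as labels. MELL provability has an elementary Turing reduction to BVASS reachability [10, 15]. The problem in (4) is recursively equivalent to EBVASS reachability [5]. ∎

### Method and sources

We view a branch of a derivation as a run of a counter system whose transitions depend on the subtrees beside the branch, as in [2, 7]. We induct on the number of counters plus the dimension of the space spanned by cycle effects, following Leroux and Schmitz [17]. The induction hypothesis is a form of the *approximability* of Guttenberg, Czerwiński and Lasota [11]. Sections 2–4 adapt their results on non-branching systems, and Lemma 5 is the pumping argument of Mayr and Kosaraju [14, 18]. We include proofs because we need variants.

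Branching makes the problem circular, because the transitions available along a branch depend on the sets $R_q$ that we want to compute. Sections 5–8 resolve this. We first compute a polyhedral cone that controls all these transitions, without knowing the sets $R_q$. Two saturation procedures then reduce the problem to smaller systems. The "sound sets" of Section 8 resemble the attractors of [2], but we use no result of that paper.

## 2. Tame sets

Vectors are compared componentwise, and $x>0$ means that every entry is positive. A number compared with a vector stands for a constant vector. We write $x|_I$ for restriction to the coordinates in $I$, and $\mathbf 1_I$ for the indicator vector of $I$.

A *linear set* $L=b+\mathbb Ng_1+\dots+\mathbb Ng_k\subseteq\mathbb Z^n$ always comes with its presentation. Its *dimension* is that of the span of its *periods* $g_j$. An *inner period* is a sum $\sum n_jg_j$ with all $n_j\ge1$; it is $0$ when $k=0$. Semilinear sets, the finite unions of linear sets, are effectively the Presburger-definable sets [9]. The operations that we perform on semilinear sets and rational polyhedral cones take elementary time.

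A set $X$ *fills* $L$ if, for every $x\in L$ and every inner period $w$, we have $x+nw\in X$ for all large $n$.

Let $X\subseteq X'\subseteq\mathbb Z^n$ and let $S$ be semilinear. A *cover of $(X,X')$ in $S$* is a finite family of linear subsets of $S$, each filled by $X'$, whose union contains $X\cap S$. A *solver* for $(X,X')$ computes a cover in any given $S$. On request it also computes the thresholds meant by "all large $n$". A pair with a solver is *tame*, and a set $X$ is tame if $(X,X)$ is. All tameness statements below are effective.

A solver either certifies that $X\cap S=\emptyset$ or produces a point of $X'\cap S$.

**Lemma 1.** *Semilinear sets are tame. Tame pairs are closed under componentwise union, intersection, and image and preimage under integer affine maps.*

*Proof.* We first observe:

$(*)$ If $X$ fills $L$, and $L'\subseteq L$ is linear of the same dimension, then $X$ fills $L'$.

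Indeed, the periods of $L'$ lie in the cone generated by those of $L$ and span the same space. An inner period $w$ of $L'$ therefore lies in the relative interior of that cone, so some multiple $kw$ is an inner period of $L$. For $x\in L'$, apply the filling property to $x,x+w,\dots,x+(k-1)w$.

Semilinear sets and unions are immediate. For an image under $\varphi$, apply $\varphi$ to a cover in $\varphi^{-1}(S)$. For the other two operations it suffices to answer linear queries $L$, which we do by induction on $\dim L$.

For an intersection, cover $(X,X')$ in $L$, and then cover $(Y,Y')$ in each resulting set. Let $L'$ be one of the sets obtained. If $\dim L'=\dim L$, then $X'\cap Y'$ fills $L'$ by $(*)$. Otherwise replace $L'$ by the answer to the query $L'$.

For a preimage, cover $(X,X')$ in $\varphi(L)$ by sets $L_i$, and split each $L\cap\varphi^{-1}(L_i)$ into linear sets $L'$. If $\dim L'=\dim L$, then $\varphi(L')\subseteq L_i\subseteq\varphi(L)$ all have the same dimension. By $(*)$, $X'$ fills $\varphi(L')$, so $\varphi^{-1}(X')$ fills $L'$. Otherwise recurse on $L'$. ∎

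Thus any set defined from tame sets by conjunction, disjunction and existential quantification is tame.

A *Dickson loop* produces pairs $(q,x)\in Q\times\mathbb N^k$, and never produces $(q,x)$ after a pair $(q,x')$ with $x'\le x$. It terminates by Dickson's lemma.

The same applies to the preorder "$e'-e\in C$" on the integer vectors of $E+C$, where $E$ is finite and $C$ is a rational polyhedral cone. Indeed, write $C=\{v: f_1(v),\dots,f_k(v)\ge0\}$ with integer linear forms $f_j$. Up to a constant shift, $(f_1,\dots,f_k)$ embeds this preorder in $\mathbb N^k$.

**Lemma 2.** *Let $X$ be tame.*

(a) *Given an integer affine map $\varphi$ with $\varphi(X)\subseteq\mathbb N^k$, one can compute a finite $X_0\subseteq X$ such that each $x\in X$ has some $x_0\in X_0$ with $\varphi(x_0)\le\varphi(x)$.*

(b) *One can compute a finite subset of $X$ that generates the same group as $X$.*

*Proof.* (a) As long as some $x\in X$ has no such $x_0$, find one and add it to $X_0$. This is a Dickson loop.

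(b) For each linear set in a cover of $X$, choose an inner period $w$ and a large $n$. Take $b+nw$, $b+(n+1)w$ and all $b+g_j+nw$. ∎

Let $U\subseteq\mathbb N^I$ be upward closed and let $J\subseteq I$. A vector $x$ *meets $U$ on $J$* if some element of $U$ agrees with $x$ on $J$. Equivalently, some minimal element of $U$ is at most $x$ on $J$. The second formulation gives:

**Lemma 3.** *Suppose $U$ is nonempty and its minimal elements are at most $N$. If $x$ does not meet $U$ on $J$, then it does not meet $U$ on $J'=\{i\in J:x(i)<N\}$. In particular, $J'\ne\emptyset$.*

## 3. Paths and cycles

From now on, the rules of a system may be any monotone *tame* relations, given by solvers. With each binary rule we tacitly include its mirror image, in which the premises are swapped. Decidability in Theorem A follows from the next statement, which we prove in Sections 3–8.

**Theorem C.** *In every system the sets $R_q$ are tame.*

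There is a *step* $(p,x)\to(q,y)$ in either of two cases:

- $(x,y)$ is an instance of a rule $p\to q$;
- $(x,z,y)$ is an instance of a rule $p,r\to q$ and $z\in R_r$. We call $z$ the *side* of the step.

The vector $x$ need not be derivable. Every child–parent pair in a derivation is a step, and steps preserve derivability.

A *path* is a possibly empty sequence of consecutive steps. Its *effect* is its last vector minus its first. A *cycle* is a path whose first and last states coincide. To *compute* a path means to compute its endpoints.

By monotonicity, a path starting at $x$ can be shifted to start at any $x'\ge x$. Hence any sequence of steps with matching states can be shifted to form a path.

Let $\Lambda$ be the group generated by the cycle effects, and let $V$ be its real span. The *rank* of the system is $d+\dim V$.

To *freeze coordinate $i$ below $N$* is to keep only the instances in which all $i$-th entries are less than $N$, and to move that entry into the state. The result is a system of dimension $d-1$. Its cycles come from cycles of the original system, so its rank is smaller.

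A system is *strongly connected* if there is a path between any two states. Assume this for the rest of the section, and assume that we know such paths. Let $c_q$ be the effect of a path from a fixed state to $q$. Then

$$\Lambda\text{ is generated by the vectors }c_p+e-c_q,\text{ where }e\text{ is the effect of a step from }p\text{ to }q.\tag{1}$$

Indeed, every cycle effect is a sum of such vectors. Conversely, appending a return path shows that each such vector is a difference of two cycle effects.

A rational vector $g$ is a *limit direction* if, for each $\varepsilon>0$, we can compute a cycle with effect $e$ and a rational $t>0$ such that $\|e/t-g\|<\varepsilon$. An *explicit cone* is a cone $K$ generated by finitely many limit directions. It lies in $V$. We write $K^\circ$ for its interior in $V$.

In the next two lemmas, $K$ is an explicit cone and we know cycles whose effects $e_1,\dots,e_k$ generate $\Lambda$. The proofs compute all paths and thresholds.

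**Lemma 4.** *For each rational $v\in K^\circ$ there is $m\ge1$ with the following property. Let $e$ be the effect of a path from $p$ to $q$, and let $\lambda\in\Lambda$. Then $e+\lambda+nv$ is the effect of a path from $p$ to $q$ for all large multiples $n$ of $m$. In particular, at every state some cycle has a positive multiple of $v$ as its effect.*

*Proof.* Choose a rational $\varepsilon>0$ with $v'=v-\varepsilon\sum e_j\in K^\circ$. The generators of $K$ span $V$, and $v'$ is a combination of them with positive coefficients. This remains true when they are replaced by close enough approximations in $V$. So $v'$ is a nonnegative rational combination of cycle effects. Clearing denominators gives $mv=\sum n_je_j+\mu$, where all $n_j\ge1$ and $\mu$ is a sum of cycle effects.

Take a cycle at $p$ that visits every state, with effect $e_0$. For large multiples $n$ of $m$, the vector $\lambda-e_0+nv$ is a sum of cycle effects. Insert these cycles into the cycle at $p$, and append the given path. ∎

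**Lemma 5.** *Let $x,y,w,w'\in\mathbb N^d$ satisfy $y-x\in c_q-c_p+\Lambda$ and $w'-w\in\Lambda\cap K^\circ$. Let $I$ and $I'$ be the sets of zero coordinates of $w$ and $w'$. Suppose there are*

- *a cycle from $(p,s)$ to $(p,s+u)$, with $s\le x$ and $u>0$ on $I$;*
- *a cycle from $(q,s'+u')$ to $(q,s')$, with $s'\le y$ and $u'>0$ on $I'$.*

*Then for all large $n$ there is a path from $(p,x+nw)$ to $(q,y+nw')$.*

*Proof.* Choose a small rational $\varepsilon>0$ such that $a=w+\varepsilon u>0$, $a'=w'+\varepsilon u'>0$ and $v=a'-a\in K^\circ$. Take $m$ from Lemma 4. Replace it by a multiple so that $m\varepsilon$ is an integer and $mv$ is the effect of a cycle $\gamma$ at $p$. The hypotheses also hold for $(x+jw,y+jw')$ with $0\le j<m$, so it suffices to treat multiples $n$ of $m$.

Fix a multiple $n_0$ of $m$ and a path $\pi$ from $p$ to $q$ with effect $y-x+n_0v$. Starting at $x+nw$:

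1. Run the first cycle $n\varepsilon$ times, reaching $x+na$.
2. Run $\gamma$ exactly $(n-n_0)/m$ times and then $\pi$, reaching $y+na'$.
3. Run the second cycle $n\varepsilon$ times, reaching $y+nw'$.

Between the iterations of phase 1, the coordinates in $I$ are at least those of $s$, and the others grow linearly with $n$. Phase 3 is symmetric. In phase 2, each piece starts at a point $x+na''$ with $a''$ on the segment $[a,a']$. So all pieces can be run when $n$ is large. ∎

## 4. Unary systems

**Proposition 6** (cf. [11]). *If all rules are unary, then the relations $\{(x,y):\text{there is a path from }(p,x)\text{ to }(q,y)\}$ are tame.*

*Proof.* We induct on the rank. Each path relation is a finite union of compositions of rules and of path relations of strongly connected components. By Lemma 1 we may therefore assume strong connectivity. Compute $\Lambda$, with generating cycles, by (1) and Lemma 2(b).

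Cover the set of effects of each rule, and let $D$ be the set of periods in these covers. If $w$ is an inner period, there are steps with effect $b+nw$ for all large $n$, and a fixed return path closes them into cycles. So $w$ is a limit direction. Every period is a limit of positive multiples of inner periods, so it is also a limit direction.

By Lemma 2(a), compute a finite set $H$ of steps such that every step effect lies in $e+\operatorname{cone}(D)$, where $e$ is the effect of a step of $H$ between the same states. Let $K$ be generated by $D$ and the effects of the simple cycles of $H$. It is explicit and contains every cycle effect.

Write $K=\{v\in V:f(v)\ge0\text{ for all }f\in\mathcal F\}$, where $\mathcal F$ is a finite set of integer linear forms, none identically zero on $V$. Using fixed return paths, compute $\kappa\ge0$ such that $f(e)\ge-\kappa$ for every path effect $e$ and every $f\in\mathcal F$.

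Intersect the query with the necessary conditions
$$x,y\ge0,\qquad y-x\in c_q-c_p+\Lambda,\qquad f(y-x)\ge-\kappa\quad(f\in\mathcal F).$$
Split the result into linear sets $L$ and treat each separately. Every period $(g,g')$ of $L$ satisfies $g'-g\in\Lambda\cap K$.

*Case 1: for some $f\in\mathcal F$, the value $f(y-x)$ is a constant $\ell$ on $L$.* On a path with endpoints in $L$, the effect of every prefix has $f$-value in $[-\kappa,\ell+\kappa]$. Record this value in the state. A rule from value $j$ to value $j'$ keeps the instances whose effect has $f$-value $j'-j$. The new rules are monotone and tame, and all cycle effects lie in $V\cap\ker f$. The induction hypothesis gives a cover in $L$.

*Case 2: there is no such $f$.* Then every inner period $(w,w')$ of $L$ satisfies $w'-w\in K^\circ$. The sets $I,I'$ of zero coordinates do not depend on the inner period, and $x|_I$ is a constant $a$ on $L$.

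Let $U_r$ be the set of $z$ such that $(r,z)$ has a path to some $(p,z')$ with $z'|_I\ge a+1$. These sets are nonempty and upward closed. Compute their minimal elements by the usual backward search [1]: while some step enters the current sets from outside, find one and add the upward closure of its source. This is a Dickson loop. Let $N$ bound the minimal elements.

If $a$ meets $U_p$ on $I$, we obtain the first cycle required by Lemma 5. Suppose it does not. By monotonicity, if the target of a step meets its set $U_r$ on some $J$, then so does the source. Apply Lemma 3 successively along any path from $(p,x)$ with $x|_I=a$. It shows that some coordinate stays below $N$ along the whole path. Freeze each coordinate in turn, apply the induction hypothesis, and take the union. This gives a cover in $L$.

The same argument for the reversed rules gives either a cover in $L$ or the second cycle required by Lemma 5. If both cycles exist, the path relation fills $L$, so $\{L\}$ is a cover. ∎

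## 5. Contracting derivations

This section applies to every system. It refines the familiar contraction arguments for coverability [1, 7].

For an instance $\sigma=(x_1,\dots,x_m,y)$, put $\delta(\sigma)=y-\sum x_j$. Raising a premise and the conclusion by the same vector leaves $\delta$ unchanged. Fix a cover of each rule, and let $D$ consist of the vectors $\delta(g)$ for the periods $g$ of these covers.

For a rule $\rho$ and $a\in\mathbb N^d$, Lemma 2(a) computes a finite set $\operatorname{Base}(\rho,a)$ of instances with conclusion at least $a$, with the following property. Every instance $\sigma$ with conclusion at least $a$ *dominates* some $\sigma_0\in\operatorname{Base}(\rho,a)$, meaning that

- the premises of $\sigma$ are at least those of $\sigma_0$, and
- $\delta(\sigma)-\delta(\sigma_0)\in\operatorname{cone}(D)$.

**Lemma 7.**

(a) *Given $(q,a)$, one can compute a finite set $\operatorname{Val}(q,a)\subseteq\{y\in R_q:y\ge a\}$ with the following property. For every derivation of a configuration $(q,y)$ with $y\ge a$, the vector $y$ is the sum of an element of $\operatorname{Val}(q,a)$, an element of $\operatorname{cone}(D)$, and effects of cycles occurring in that derivation.*

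(b) *Given $B$, one can compute $N$ with the following property. If in some derivation every coordinate is at least $N$ at some node, then some derivable vector is at least $B$ in all coordinates.*

*Proof.* (a) A *plan* is a finite tree labelled by configurations. A node labelled $(q,a)$ carries a rule $\rho$ with target state $q$ and an instance in $\operatorname{Base}(\rho,a)$. Its children are labelled by the premises of that instance. No node labelled $(q,a)$ may have a proper descendant labelled $(q,a')$ with $a'\ge a$.

By the lemmas of Dickson and König, only finitely many label sequences from a given root obey these conditions. So the plans with that root can be listed.

The *value* of a plan is the sum of $\delta$ over its instances. By monotonicity and induction, the value of a plan for $(q,a)$ belongs to $R_q$ and is at least $a$. Let $\operatorname{Val}(q,a)$ be the set of these values.

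We extract a plan from a derivation from the top down. Suppose the current label is $(q,a)$ and the current derivation node has state $q$ and vector at least $a$. Move to a lowest node in its subtree with these two properties. The skipped path is a cycle. Choose an element of $\operatorname{Base}(\rho,a)$ dominated by the instance used at the new node, and continue with the children.

Choosing a lowest node ensures the condition on descendants. The root vector and the value of the plan differ by the skipped cycle effects and the vectors $\delta(\sigma)-\delta(\sigma_0)$.

(b) Form a system with states $(q,J)$, where $J\subseteq\{1,\dots,d\}$. Each old rule gives its conclusion the union of the sets $J$ of its premises. Add *marking rules* $(q,J)\to(q,J\cup\{i\})$ with instances $(x+B\mathbf 1_{\{i\}},x)$. For such a rule, let $\operatorname{Base}(\rho,a)$ consist of the instance with $x=a$. If a state with $J=\{1,\dots,d\}$ has a derivation, then omitting its marking rules derives a vector at least $B$ in the old system.

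Consider all label sequences allowed in (a) that start with such a state and the vector $0$. Let $N-B$ bound their entries.

Now take a derivation as in (b). For each $i$, choose a node whose $i$-th entry is at least $N$. Directly above it, insert a marking node for $i$ with the *same* vector. Give each node the set $J$ of marks in its subtree.

The extraction in (a) still works on this tree. At a marking node with label vector $a$, the child's vector is at least $a+B\mathbf 1_{\{i\}}$, because $a(i)+B\le N$. We obtain a plan, and hence a derivation, for a state with $J=\{1,\dots,d\}$. ∎

In particular, $R_q$ contains a vector at least $a$ exactly when $\operatorname{Val}(q,a)\neq\emptyset$.

## 6. First reductions

We prove Theorem C by induction on the rank. The case $d=0$ is a finite fixed-point computation, so assume $d\ge1$.

### Strong connectivity

Compose each nullary and binary rule with the path relations of the unary rules, and then delete the unary rules. By Proposition 6 the new rules are tame.

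Next delete every binary rule that has no instance with derivable premises. To test this, apply Lemma 7(a) to the premises of each element of $\operatorname{Base}(\rho,0)$. When the test succeeds, it provides such an instance.

These operations preserve the sets $R_q$ and do not increase the rank. If no binary rule remains, we are done.

If the system is not strongly connected, split $Q$ into nonempty sets $Q_1,Q_2$ such that rules with target in $Q_1$ have all premises in $Q_1$. Solve the system on $Q_1$. In the other rules, existentially quantify each premise with a state $r\in Q_1$ over the tame set $R_r$. This leaves a system on $Q_2$. Both systems have fewer states and no larger rank.

By a secondary induction on $|Q|$, we may thus assume that the system is strongly connected, has a binary rule, and has no unary rules. We know a path $\pi_{pq}$, with effect $e_{pq}$, between any two states. Every state occurs as a premise of a nonempty binary rule.

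### A positive cycle

Fix an instance $(x_0,z_0,y_0)$ of a rule $p_0,r_0\to q_0$. Let $M$ bound its entries and the entries of the endpoints of all $\pi_{pq}$. Put $B=4M+1$, and test whether some derivable vector is at least $B$.

If none is, Lemma 7(b) gives $N$ such that every derivation keeps some coordinate below $N$. Freezing each coordinate in turn finishes the proof by induction.

Otherwise, let $y\in R_q$ with $y\ge B$. Then $z=y+e_{qr_0}$ lies in $R_{r_0}$ and is at least $3M+1$. Take the step from $(p_0,x_0)$ to $(q_0,y_0+z-z_0)$, followed by $\pi_{q_0p_0}$. This cycle ends at a vector at least $M+1$, so its effect $u$ satisfies $u\ge1$.

The vector $c=y+e_{qp_0}$ lies in $R_{p_0}$ and is at least $M$. For every state $r$, put $c_r=c+e_{p_0r}$. Then

$$c_r+nu\in R_r\qquad\text{for all }n\in\mathbb N.\tag{2}$$

Statement (1) holds for these vectors $c_r$, since the common summand $c$ cancels.

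Call a configuration *usable* if it is a premise of some binary instance. At each state, the usable vectors form a nonempty, upward closed, tame set. Remove all unusable axioms. They occur only in one-node derivations, so they can be added back to the sets $R_q$ at the end. The steps do not change. Replacing $c$ by $c+nu$ for a large $n$ preserves (2).

### The lattice

Put $Z_q=(c_q+\Lambda)\cap\mathbb N^d$.

**Lemma 8.** *One can compute cycles whose effects generate $\Lambda$. We have $R_q\subseteq Z_q$. If an instance of a rule $p,r\to q$ has premises in $Z_p$ and $Z_r$, then its conclusion is in $Z_q$.*

*Proof.* Let $Y$ be the tame set consisting of

- $c_p+c_r+\delta(\sigma)-c_q$ for each instance $\sigma$ of a rule $p,r\to q$, and
- $z-c_r$ for each axiom $(r,z)$.

By (2), the second premise of any instance $\sigma$ can be raised to a derivable vector $c_r+nu$. This gives a step with effect $\delta(\sigma)+c_r+nu$. By (1), vectors of the first kind lie in $\Lambda$.

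An axiom $(r,z)$ is the second premise of some $\sigma$, which gives a step with effect $\delta(\sigma)+z$. Comparing the two steps gives $z-c_r\in\Lambda$. Thus the group $\langle Y\rangle$ is contained in $\Lambda$.

Induction on derivations gives $R_q\subseteq c_q+\langle Y\rangle$. So all the generators in (1) lie in $\langle Y\rangle$, and $\Lambda=\langle Y\rangle$. Lemma 2(b) gives finitely many generators in $Y$. The steps just constructed turn them into cycles as in the proof of (1). ∎

## 7. A cone that controls all steps

We do not yet know that the step relation is tame. Nevertheless, we can compute the directions in which its effects are unbounded.

**Lemma 9.** *One can compute semilinear sets $S_q$ with $R_q\subseteq S_q\subseteq Z_q$, a finite set $E$, and an explicit cone $C$ such that:*

(a) *every step has its effect in $E+C$;*

(b) *the periods of every linear subset of $S_q$ lie in $C$.*

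*Proof.* Apply Section 5 to the present system.

**Part 1: an upper bound on $R_q$.** Consider a rule $\rho$ of shape $p,r\to q$, an instance $\sigma_0=(x,z,y)\in\operatorname{Base}(\rho,0)$, and a vector $v\in\operatorname{Val}(r,z)$. Raising $z$ to $v$ gives a step from $p$ to $q$ with effect $\delta(\sigma_0)+v$. Let $H_0$ be the finite set of these steps. Let $A$ be the cone generated by $D$ and the effects of the simple cycles of $H_0$. We claim:

$$y\in R_q\text{ and }y\ge a\quad\Longrightarrow\quad y\in\operatorname{Val}(q,a)+A.\tag{3}$$

We induct on the derivation. Each step in it uses an instance that dominates some $\sigma_0\in\operatorname{Base}(\rho,0)$. The side of the step has a smaller derivation and is at least the second premise of $\sigma_0$. By induction, the effect of the step lies in $e+A$, where $e$ is the effect of a step of $H_0$ between the same states. Hence every cycle in the derivation has its effect in $A$. Lemma 7(a) gives (3).

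Put
$$S_q=Z_q\cap(\operatorname{Val}(q,0)+A),\qquad A_+=A\cap\mathbb R^d_{\ge0}.$$
The periods of any linear subset of $S_q$ lie in $A_+$.

**Part 2: every direction in $A_+$ is approached by derivable vectors.** Call a rational vector $v>0$ *attainable* if, for each $\varepsilon>0$, we can compute arbitrarily large $t$ and vectors in all the sets $R_q$ within distance $\varepsilon t$ of $tv$. It suffices to do this for one state, because the paths $\pi_{pq}$ can be run from all large vectors. Attainable vectors are closed under positive rational scaling, and $u$ is attainable by (2).

Below, $\approx$ denotes an error that can be made an arbitrarily small fraction of $t$. Let $\Delta\ge1$ bound the absolute values of the entries of the generators of $A$ and of the periods in the covers of the rules.

*Claim. If $v$ is attainable, $h$ is a generator of $A$, and $s$ is rational with $0<s\le\min_i v(i)/(4\Delta)$, then $v+sh$ is attainable.*

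If $h$ is a cycle effect, start at a derivable vector $\approx tv$ and run the cycle $\lfloor ts\rfloor$ times. The bound on $s$ keeps all entries of order $t$.

Otherwise $h=\delta(g)$, where $g$ is a period of a linear set filled by a rule. Let $b$ be its base and let $w$ be the sum of its periods. For each $k$, the vector $b+n(kg+w)$ is an instance for all large $n$. So, for any fixed $s'>0$ and all large $t$, the rule has an instance $\approx ts'g$.

If the rule is binary, take $s'=2s$. Up to the error, both premises are at most $t\min_i v(i)/2$. Raise both to derivable vectors $\approx tv$. The new conclusion is derivable and is $\approx 2t(v+sh)$.

If the rule is nullary, take $s'=s$, obtaining an axiom $z\approx tsh$. Since $z$ is usable, it is at least the second premise of an instance in one of the finite sets $\operatorname{Base}(\rho,0)$. Raise that premise to $z$, and raise the first premise to a derivable vector $\approx tv$. The conclusion is $\approx t(v+sh)$. This proves the claim.

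Now let $v=\sum\lambda_jh_j\in A_+$ be rational, where the $h_j$ are generators of $A$ and the $\lambda_j$ are positive rationals. Starting at $u$, perform $k$ rounds, each adding the vectors $(\lambda_j/k)h_j$ in turn.

The segment $[u,u+v]$ has all entries at least $1$. Choose $k$ so large that every intermediate point is within $1/2$ of this segment and $\lambda_j/k\le1/(8\Delta)$ for all $j$. The claim then applies to every addition, so $u+v$ is attainable. Scaling gives

$$v+\varepsilon u\text{ is attainable for all rational }v\in A_+\text{ and }\varepsilon>0.\tag{4}$$

**Part 3: the cone.** Suppose a rule $p,r\to q$ has instances $b+nw$ for all large $n$, where $w=(w_1,w_2,w_3)$ and $w_2\in A_+$. We show that $w_3-w_1$ is a limit direction.

By (4), take $z\in R_r$ with $z\approx t(w_2+\varepsilon u)$. Since $u\ge1$, a close enough approximation makes $z$ larger than the second premise of $b+\lfloor t\rfloor w$. Raising that premise to $z$ gives a step with effect $\approx t(w_3-w_1+\varepsilon u)$. Close it into a cycle with $\pi_{qp}$, and take $\varepsilon$ small.

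Taking any instance $b$ and $w=(0,v,v)$ shows that every integer vector $v\in A_+$ is a limit direction.

Next, cover each rule $p,r\to q$ in the semilinear set $\mathbb N^d\times S_r\times\mathbb N^d$. The argument applies to all inner periods of these covers. By approximation, $g_3-g_1$ is a limit direction for each period $(g_1,g_2,g_3)$.

Let $C$ be generated by these differences and by integer generators of $A_+$. Let $E$ consist of the vectors $b_3-b_1$ for the bases $(b_1,b_2,b_3)$ of these covers. Then (a) holds because $R_r\subseteq S_r$, and (b) holds because $A_+\subseteq C$. ∎

## 8. The two saturations

We first answer queries that point into the interior of an explicit cone. Such a query may still fix some counters exactly.

**Lemma 10.** *Let $K$ be an explicit cone. Let $L\subseteq Z_q$ be a linear set whose inner periods all lie in $K^\circ$. One can compute a cover of $R_q$ in $L$.*

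*Proof.* Let $I$ be the set of coordinates that are constant on $L$. Every inner period of $L$ lies in $\Lambda$, vanishes on $I$, and is positive elsewhere.

Call an upward closed set $U\subseteq\mathbb N^I$ *sound for $r$* if the following holds. For every $x\in Z_r$ with $x|_I\in U$ and every inner period $w$ of $L$, we have $x+nw\in R_r$ for all large $n$. Unions of sound sets are sound. We maintain a nonempty sound set $U_r$ for each state $r$.

**Initialisation.** Fix an inner period $w_0$ and a rational $\varepsilon>0$ with $w_0-\varepsilon u\in K^\circ$. By Lemma 4 there is a cycle at $r$ whose effect is negative on $I$. Let $s'$ be its last vector, and let $U_r$ be the upward closure of $s'|_I$.

For soundness, apply Lemma 5 from $(p_0,c)$ with direction $0$ to $(r,x)$ with direction $w$. The first cycle is the positive cycle of Section 6. The second is the one just found.

**Typed derivations.** Let $N$ bound the minimal elements of the current sets $U_r$. A *type* is a triple $(r,J,a)$, where $J\subseteq I$, $a\in\{0,\dots,N-1\}^J$, and $a$ does not meet $U_r$ on $J$. There are finitely many types, and each has $J\neq\emptyset$.

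A *typed derivation* is a derivation in which each node $(r,x)$ is given a type $(r,J,x|_J)$, such that the set $J$ of each child is contained in that of its parent. Let $X_\theta$ be the set of root vectors of typed derivations with root type $\theta$.

The sets $X_\theta$ are tame, by induction on $|J|$. For a fixed $J$, take the types with this $J$ as states, and restrict the instances to match the types. Existentially quantify each premise whose type $\theta'$ has a smaller set over $X_{\theta'}$. Then delete the coordinates in $J$, which the states determine.

The resulting rules are tame and monotone in the remaining coordinates. Their steps come from steps of the original system. Since $J\neq\emptyset$, the rank is smaller, and the main induction hypothesis applies.

**Enlarging the sound sets.** Call $(r,x)$ *$J$-open* if $x\in Z_r$ and $x$ meets $U_r$ on $J$. A *leak* consists of a type $(q',J,a)$ and an instance $(x,z,y)$ of a rule $p,r\to q'$ such that

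- $y|_J=a$;
- $(p,x)$ is $J$-open;
- $(r,z)$ is $J$-open, or $z\in X_{\theta'}$ for some type $\theta'$ with state $r$.

These conditions are tame, so we can find a leak if one exists. Suppose we find one. By Lemma 8, $y\in Z_{q'}$.

Compute generators $h_1,\dots,h_k$ of the monoid $\Lambda|_I\cap\mathbb N^I$, and put $N'=2N+\|\sum h_j\|_\infty$. We show that the upward closure of
$$a^+=y|_I+N'\mathbf 1_{I\setminus J}$$
is sound for $q'$.

Let $y'\in Z_{q'}$ with $y'|_I\ge a^+$. Put $v=y'-y\in\Lambda$ and write $v|_I=\sum n_jh_j$ with $n_j\in\mathbb N$. Choose $v_1\in\Lambda$ with $v_1|_I=\sum\lfloor n_j/2\rfloor h_j$, and put $v_2=v-v_1$. Each of $v,v_1,v_2$ is nonnegative on $I$ and at least $N$ on $I\setminus J$.

Let $v'$ be any of these three vectors and let $w$ be an inner period. For large $n$ we have $v'+nw\ge0$. Adding $v'+nw$ to a $J$-open premise keeps it in its lattice coset and puts its $I$-part in the sound set of its state. By soundness, the raised premise is derivable for all large $n$.

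If $z$ is derivable, raise $x$ by $v+nw$. If both premises are $J$-open, raise $x$ by $v_1+nw$ and raise $z$ by $v_2+n'w$, for a fixed large $n'$. In both cases, $y'+nw\in R_{q'}$ for all large $n$. This proves soundness.

The vector $a^+$ agrees with $a$ on $J$, so it is not in $U_{q'}$. Add its upward closure to $U_{q'}$, recompute the types, and repeat. This is a Dickson loop, so eventually there is no leak.

**When there is no leak.** We claim that if $y\in R_{q'}$ and $\theta=(q',J,y|_J)$ is a type, then $y\in X_\theta$.

We induct on the derivation. Axioms are immediate. Consider the two premises of the last rule. A premise that is not $J$-open has, by Lemma 3, a type $\theta'$ whose set is contained in $J$. By induction it lies in $X_{\theta'}$. If either premise were $J$-open, we would therefore have a leak, possibly for the mirror rule. So neither is, and $y\in X_\theta$.

Finally, let $a$ be the common $I$-part of the points of $L$. If $a\in U_q$, then $R_q$ fills $L$. Otherwise Lemma 3 gives a type $\theta=(q,J,a|_J)$. By the claim, $R_q\cap L=X_\theta\cap L$, and we use the solver for $X_\theta$. ∎

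The second saturation finds an explicit cone large enough to handle every query.

Let $H$ be a finite set of known steps. A step is *$H$-regular* if its effect lies in $e+C$, where $e$ is the effect of a step of $H$ between the same states. Let $R_q^H\subseteq R_q$ consist of the vectors that have a derivation in which every child–parent step is $H$-regular.

**Lemma 11.** *The pair $(R^H_q,R_q)$ is tame.*

*Proof.* Let $K$ be generated by $C$ and the effects of the simple cycles of $H$. It is explicit. Write $K=\{v\in V:f(v)\ge0\text{ for all }f\in\mathcal F\}$, where $\mathcal F$ is a finite set of integer linear forms, none identically zero on $V$.

Compute $\kappa\ge0$ such that every $f\in\mathcal F$ is at least $-\kappa$ on all the sets $S_r$ and on the effects of all paths of $H$-regular steps. The first is possible by Lemma 9(b). For the second, a walk in $H$ decomposes into simple cycles and fewer than $|Q|$ further steps.

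Intersect the query with $S_q$ and split it into linear sets $L$. The periods of $L$ lie in $K$. If no $f\in\mathcal F$ is constant on $L$, then all inner periods lie in $K^\circ$, and Lemma 10 applies.

Otherwise some $f\in\mathcal F$ has a constant value $\ell$ on $L$. In an $H$-regular derivation with root vector in $L$, every vector $x$ satisfies
$$-\kappa\le f(x)\le\ell+\kappa.$$
Form a system with states $(r,j)$, for integers $j$ in this interval:

- The axioms at $(r,j)$ are the axioms $x$ at $r$ with $f(x)=j$.
- A rule $(p,j_1),(r,j_2)\to(q',j)$ keeps the instances $\sigma$ with $f(\delta(\sigma))=j-j_1-j_2$.

These rules are tame. They are monotone because the restriction concerns only $\delta$.

By induction, every vector derivable at $(r,j)$ has $f$-value $j$. So a step from $(p,j_1)$ to $(q',j)$ has an effect of $f$-value $j-j_1$. Every cycle effect therefore lies in $V\cap\ker f$, and the rank is smaller.

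By the main induction hypothesis, the set $X$ derivable at $(q,\ell)$ is tame. Since $R^H_q\cap L\subseteq X\subseteq R_q$, a cover of $X$ in $L$ is a cover of $(R_q^H,R_q)$ in $L$. ∎

**End of the proof of Theorem C.** Start with $H=\emptyset$. For each rule $p,r\to q$, consider its instances $(x,z,y)$ for which the effect $y-x$ fails the $H$-regularity condition. They form a tame set. Intersect it with the tame pair given by the conditions $z\in R^H_r$ and $z\in R_r$. By Lemmas 1 and 11, we obtain one of two outcomes.

1. For some rule, we find such an instance with $z\in R_r$. It is a step that is not $H$-regular. Add it to $H$ and repeat.
2. We certify that no rule has such an instance with $z\in R_r^H$.

By Lemma 9(a), all step effects lie in $E+C$. The repetitions therefore form a Dickson loop, and outcome 2 eventually occurs.

At that point every derivation is $H$-regular, by induction on its size. Its two immediate subderivations are regular, so outcome 2, applied to its last rule and to the mirror rule, shows that both steps into the root are regular. Hence $R_q^H=R_q$, and Lemma 11 gives a solver for $R_q$. ∎

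## 9. Complexity

Recall that $F_0(n)=n+1$, $F_{\alpha+1}(n)=F_\alpha^{n+1}(n)$ and $F_\lambda(n)=F_{\lambda(n)}(n)$, with the standard fundamental sequences [19]. For an increasing function $\tau$ with $\tau(n)>n$, define
$$\Phi_0(\tau)(n)=\tau^{n+1}(n),\qquad \Phi_{k+1}(\tau)(n)=\bigl(\Phi_k^{\,n+1}(\tau)\bigr)(n).$$
These expressions are monotone in $k$, $\tau$ and $n$. By induction, $\Phi_k(F_\alpha)=F_{\alpha+\omega^k}$ whenever $\alpha$ is a multiple of $\omega^k$.

A solver is *$\tau$-bounded from $n$* if, for all $m\ge n$, it answers cover and threshold queries of size at most $m$ in time $\tau(m)$. We always take $\tau(m)\ge2^m$.

A construction has *level $k$* if it turns finite data of size $n$, together with solvers that are $\tau$-bounded from $n$, into a solver that is $\Phi_k(\tau)$-bounded from $n$. Preprocessing is charged to each query. We use the same term for subroutines that compute finite objects.

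Each of the following operations raises the level by at most an absolute constant.

**(i) Bounded control.** This covers sequential composition, elementary computations, and loops or recursions whose length or depth is computed in advance. Each requires boundedly many compositions and applications of $\Phi_0$, and $\Phi_0\circ\Phi_k\le\Phi_{k+1}$ on positive arguments.

**(ii) Nesting.** Suppose the solvers produced by level-$k$ constructions are fed into further such constructions, to a depth $N$ computed in advance. The cost is bounded by $\Phi_k^N(\tau)(m)\le\Phi_{k+1}(\tau)(\max(m,N))$.

**(iii) Dickson loops.** The argument is standard; compare [8]. Suppose a round takes the size from $n$ to at most $h(n)$, where size includes elapsed time.

Maintain a list of *boxes* $\{q\}\times B_1\times\dots\times B_k$, each $B_i$ being $\mathbb N$ or a singleton, that covers all pairs the loop may still produce. When $(q,x)$ is produced, choose a box containing it. Replace that box by all boxes obtained by fixing one infinite side $i$ to a value below $x(i)$. Counting this list in the size changes $h$ only elementarily.

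Let $h_j(n)$ bound the size after a sequence of rounds that hit only boxes with fewer than $j$ infinite sides. If a sequence hits only boxes with at most $j$ infinite sides, then at most $n$ of its rounds hit a box with exactly $j$, since no such box is created. We may therefore take $h_0=h$ and
$$h_{j+1}=\Phi_0(h_j\circ h_j)\le\Phi_0^2(h_j).$$
As $k\le n$, the whole loop costs at most $h_{k+1}(n)\le\Phi_1(h)(2n+1)$.

We now check that the proof uses only these operations.

- Lemma 1 is a recursion of depth at most the dimension. By (ii), arbitrary positive existential definitions have constant level.
- Lemma 2(a), the backward search in Proposition 6, and the branches explored in Lemma 7 are Dickson loops.
- The approximations in Lemma 9 use a number of additions computed in advance. For each addition, the required accuracy and scale determine, with at most one threshold query, the accuracy and scale required of the preceding vector. This is a recursion of known depth.
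- Lemmas 4 and 5 use these approximations and elementary linear algebra.
- The splitting in Section 6 nests $O(|Q|)$ constructions.
- The two saturations in Section 8 are Dickson loops. Each round builds its solvers afresh from the original rules and the current finite data, so solvers are not nested across rounds. Within a round, the sets $X_\theta$ require at most $d$ nested constructions of smaller rank.
- Thresholds for the sound sets are computed by recursion through the completed rounds, following the proof of soundness.

Thus one induction step raises the level by at most a constant, both in Proposition 6 and in Theorem C. The rank is at most $2d$, so the whole construction has level $O(d+1)$.

Presburger-definable rules have elementary solvers, whose running time is bounded by $\Phi_j(F_0)$ for a fixed $j$. The total time is therefore at most
$$\Phi_{c(d+1)}(F_0)(n)=F_{\omega^{c(d+1)}}(n)$$
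for an absolute constant $c$. Finally, $R_q\cap S$ is empty exactly when the computed cover of $R_q$ in $S$ is empty. This proves Theorem A. ∎

The gap between the Ackermannian lower bound and this upper bound remains open, for both BVASS and EBVASS.
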